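\documentclass[letterpaper,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ay}{\langle y\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\Win}{W_{\mathrm{in}}}
\newcommand{\Wout}{W_{\mathrm{out}}}

\begin{document}

\title[Prescribing the singularity model of the MCF]{Prescribing the singularity model of a mean curvature flow with bounded mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

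\begin{abstract}
Vel\'azquez's solution to the mean curvature flow has a type II singularity whose model, as Guo and Sesum proved, is a minimal hypersurface tangent to Simons' cone at infinity. We show that symmetry, stability and high dimension are all unnecessary once the ambient metric may be perturbed. Every nondegenerate minimal hypersurface tangent to a regular cone at infinity is the singularity model of a closed embedded flow with bounded mean curvature, in a smooth metric arbitrarily close to any given one. The curvature scale can be prescribed, and the model can be made to travel along a path of such hypersurfaces. Consequently, singularity models need not be unique, the curvature can blow up arbitrarily fast while the mean curvature stays bounded, and the extension conjecture fails for a dense set of metrics in ambient dimensions four to seven.
\end{abstract}

\maketitle

\section{Introduction}

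Minimal hypersurfaces entered the singularity theory of the mean curvature flow (MCF) through an example of Vel\'azquez \cite{V}. With the later work of Guo and Sesum \cite{GS} and of Stolarski \cite{St}, the example can be summarized as follows.

\begin{thm}
Let $m\geq4$ and let $\cC\subset\R^{2m}$ be Simons' cone. For each $\kappa$ in a certain increasing sequence of positive numbers, there is an $O(m)\times O(m)$ invariant MCF $\{\Sigma_t\}_{t_0\leq t<0}$ with these properties as $t\nearrow0$.

1. The hypersurfaces $(-t)^{-1/2}\Sigma_t$ converge to $\cC$.

2. The hypersurfaces $(-t)^{-1/2-\kappa}\Sigma_t$ converge to a smooth minimal hypersurface tangent to $\cC$ at infinity.

3. For the smallest $\kappa$ and $m\geq5$, the latter convergence is locally smooth, and the mean curvature blows up more slowly than the second fundamental form \cite{GS}. For suitable larger $\kappa$, the mean curvature stays bounded \cite{St}.
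\end{thm}

These solutions are built from eigenfunctions of the linearized rescaled flow on $\cC$, and the eigenvalue determines $\kappa$. The method relies on the stability of the cone. Liu \cite{Li} extended it to compact hypersurfaces, and Huang \cite{Hu} to further strictly stable minimizing cones. In each case the model is a leaf of the Hardt--Simon foliation \cite{HS}, and the curvature grows like a power of $1/|t|$.

Guo and Sesum ask what the model of Vel\'azquez's singularity is, and whether its mean curvature blows up. Both questions have a general form. The first is which minimal hypersurfaces can be singularity models, at what scales they appear, and whether a singularity has only one model. (For self-shrinkers, the realization problem is treated in \cite{LZ,CLSZ}.) The second is the extension problem: must the mean curvature blow up at the first singular time? For closed embedded surfaces in $\R^3$ it must, by Li and Wang \cite{LW}; see also \cite{BK}. The extension conjecture predicts the same for embedded hypersurfaces of dimension $n\leq6$, where there are no nonflat stable regular cones. In these dimensions Ilmanen conjectured that tangent flows are smooth \cite[Open Problem 3]{I}, and Han \cite{Ha} proved extension under an additional bound on the Morse index.

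We answer these questions for smooth ambient metrics. A minimal hypersurface of $\R^{n+1}$ tangent to a regular cone at infinity is called \emph{nondegenerate} if no nonzero Jacobi field on it is $O(|y|^{\beta})$ with $\beta<-\frac{n-2}{2}$ (see Definition \ref{family}). It may have infinite Morse index. Smooth functions $\ell:(-1,0)\to(0,\infty)$ and $\sigma:(-1,0)\to[0,1]$ form an \emph{admissible pair} if $\ell$ is nonincreasing, $\ell\to0$ as $t\nearrow0$, and for $t$ near $0$
\begin{equation}\label{adm}
|\partial_t^j\ln\ell|+|\partial_t^j\sigma|\leq C(j,\ep)\,\ell^{-\ep}\qquad\text{for all }j\geq1,\ \ep>0.
\end{equation}
For example, if $w$ is smooth and decreasing on $[-1,0]$ with $w(0)=0$, then
\begin{equation}\label{example pair}
\ell=e^{-1/w},\qquad\sigma=\sin^2(1/w)
\end{equation}
is admissible. One may also take $\sigma$ constant.

\begin{thm}\label{main}
Let $n\geq3$. Let $\{\cM_\sigma\}_{0\leq\sigma\leq1}$ be a smooth family of nondegenerate minimal hypersurfaces of $\R^{n+1}$ tangent to a regular cone $\cC$ at infinity, and let $(\ell,\sigma)$ be an admissible pair. Let $U$ be a normal coordinate ball centered at a point $O$ of a Riemannian manifold $(\mathcal N^{n+1},\bar g)$.

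Then there are a smooth metric $g$ on $\mathcal N$ and a MCF $\{\Sigma_t\}_{t_0\leq t<0}$ of closed, connected, embedded hypersurfaces in $(U,g)$ with the following properties.

1. The tensor $g-\bar g$ has compact support in $U$ and vanishes to infinite order at $O$. For any given $k$, its $C^k$ norm can be made arbitrarily small.

2. As $t\nearrow0$, the hypersurfaces $\Sigma_t$ converge smoothly away from $O$. The rescaled hypersurfaces $(-t)^{-1/2}\Sigma_t$ converge to $\cC$ with multiplicity one.

3. Suppose that $t_i\nearrow0$ and $\sigma(t_i)\to\sigma_\infty$. Then the flows $s\mapsto\ell(t_i)^{-1}\Sigma_{t_i+\ell(t_i)^2s}$ converge locally smoothly to the static flow $\cM_{\sigma_\infty}$. Moreover,
\[
\ell(t)\max|A_{\Sigma_t}|=\max|A_{\cM_{\sigma(t)}}|+o(1).
\]

4. The mean curvature is uniformly bounded. In fact $|H_{\Sigma_t}(x)|\leq C(|x|+\ell(t))^{1/2}$.
\end{thm}

\begin{proof}
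The flow and the metric are constructed in Theorem \ref{existence}, which also gives 1. Statements 2--4 are Proposition \ref{behavior}.
\end{proof}

\begin{cor}\label{consequences}
Each of the following occurs after an arbitrarily small smooth perturbation of any metric on any manifold of dimension $n+1$.

1. For $3\leq n\leq6$, a closed embedded MCF has bounded mean curvature up to its first singular time, and its tangent flow is a singular, unstable minimal cone.

2. In 1, given any continuous function $\Phi$ on $(-1,0)$, one can arrange that $\max|A_{\Sigma_t}|\geq\Phi(t)$ for all $t$ near the singular time $0$.

3. For $n=13$, a closed embedded MCF with bounded mean curvature has a single singular point with two singularity models that are not similar to each other. Both appear at the scale of the maximal curvature.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with the pair \eqref{example pair}. For 1 and 2, use the hypersurface of Lemma \ref{low} and let $w$ tend to zero fast enough. For 3, use the family of Lemma \ref{fourteen}.
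\end{proof}

The perturbation of the metric depends on the flow and is not real analytic. We do not settle the extension problem for closed hypersurfaces in the Euclidean metric itself when $3\leq n\leq6$. Corollary \ref{consequences} shows that any proof of it, or of Ilmanen's conjecture, must use a property of that metric which small smooth perturbations destroy.

The proof starts from a formal solution with the prescribed scale and model. If the cone is unstable, this solution acquires more and more unstable directions as $\ell\to0$, so one cannot expect to correct it with finitely many parameters in the initial data. We use the metric instead. The idea of absorbing an error into a smooth metric comes from Simon \cite{Si} and, for the MCF, from Tsiamis \cite{T}. The flows in \cite{T} are mean convex and meet each point only once, whereas ours return to points they have already visited.

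We deal with this in three steps. First, we add to the formal solution the term $t\,r^\gamma\psi$, where $r^\gamma\psi$ is a Jacobi field of the cone. The motion is then monotone except near the tip and near the nodal set of $\psi$. Where it is monotone, a change of metric can supply a damping force. Second, we solve the linearized equation near the tip with no boundary condition, by the duality method of control theory (see \cite{FI}). The damping absorbs the error made in cutting this solution off. Third, the change of metric made for one time is felt by the tip at earlier times. This effect is small, and we include it in a fixed point problem for the metric.

Section \ref{minimal} contains the elliptic theory and the examples. In Section \ref{admissible} we build the approximate flow. In Section \ref{construction} we state two key estimates, Propositions \ref{linear} and \ref{nonlinear}, and use them to construct the flow and the metric. Section \ref{singularity} describes the singularity. The two propositions are proved in Sections \ref{L2} and \ref{smooth}.

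\section{Minimal hypersurfaces tangent to a regular cone at infinity}\label{minimal}

Let $\Gamma\subset\mathbb S^n$ be a closed, connected, embedded minimal hypersurface other than an equator. We call
\[
\cC=\{r\omega\,|\,r>0,\ \omega\in\Gamma\}
\]
a \emph{regular cone}, and write $N_\cC$ for its unit normal and $L_\cC$ for its Jacobi operator. If $-(\Delta_\Gamma+|A_\Gamma|^2)\psi=\mu\psi$, then $L_\cC(r^\gamma\psi)=0$ whenever
\begin{equation}\label{roots}
\gamma(\gamma+n-2)=\mu.
\end{equation}
The real parts of these roots are the \emph{critical weights}. They form a discrete unbounded set, symmetric about $\beta_*=-\frac{n-2}2$.

\begin{defn}\label{family}
Let $M$ be a connected manifold containing $\cC\cap\{r>r_*\}$ as the complement of a compact set. Let $Y_\sigma:M\to\R^{n+1}$, $0\leq\sigma\leq1$, be minimal embeddings depending smoothly on $\sigma$. The hypersurfaces $\cM_\sigma=Y_\sigma(M)$ form a \emph{smooth family tangent to $\cC$ at infinity} if, for some $\delta\in(0,1]$ and for $r=|y|>r_*$,
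\[
Y_\sigma(y)=y+\zeta_\sigma(y)N_\cC(y),\qquad|\nabla^i\partial_\sigma^j\zeta_\sigma|\leq C(i,j)\,r^{1-\delta-i}\quad(i,j\geq0).
\]
We say that $\cM_\sigma$ is \emph{nondegenerate} if no nonzero Jacobi field on it is $O(r^\beta)$ with $\beta<\beta_*$. A single hypersurface is regarded as a constant family.
\end{defn}

A dilation of the family can be compensated by multiplying $\ell$ by a constant. So we assume that $r_*=1$, and that $|\zeta_\sigma|/r+|\nabla\zeta_\sigma|$ is small. Decreasing $\delta$, we also assume that $k-\delta$ is not critical for any integer $k$. Fix a smooth function $\ay\geq1$ on $M$ which equals $r$ for $r\geq2$ and is at most $2$ elsewhere. Fix a smooth family of unit vector fields $N_\sigma$ transverse to $\cM_\sigma$, with $N_\sigma=N_\cC$ for $r\geq2$. Let $L_\sigma$ be the Jacobi operator of $\cM_\sigma$.

Fix $\alpha\in(0,1)$, and let $C^{k,\alpha}_\beta$ be the usual weighted H\"older space of functions of size $r^\beta$ on $\cC$, or $\ay^\beta$ on $M$. For noncritical $\beta$ the following facts are standard \cite{LM,MP}.
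\begin{itemize}
\item[(F1)] $L_\cC:C^{2,\alpha}_\beta(\cC)\to C^{0,\alpha}_{\beta-2}(\cC)$ is an isomorphism. The inverses for two weights agree on their common domain if no critical weight lies between them.
\item[(F2)] $L_\sigma$ is Fredholm from $C^{2,\alpha}_\beta(M)$ to $C^{0,\alpha}_{\beta-2}(M)$, and between the corresponding weighted Sobolev spaces. Its kernel consists of the Jacobi fields which are $O(r^\beta)$, and is locally constant in $\beta$. It is onto if no nonzero Jacobi field is $O(r^{2-n-\beta})$.
\end{itemize}
In particular, nondegeneracy is equivalent to injectivity at a single weight slightly below $\beta_*$, so it is an open condition in $\sigma$.

\begin{lem}\label{elliptic}
Suppose that every $\cM_\sigma$ is nondegenerate.

1. For noncritical $\beta>\beta_*$, the operator $L_\sigma:C^{2,\alpha}_\beta\to C^{0,\alpha}_{\beta-2}$ has a bounded right inverse which depends smoothly on $\sigma$.

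2. For every sufficiently small $\ep>0$ and all $\phi\in C_c^\infty(M)$,
\begin{equation}\label{elliptic estimate}
\sum_{i=0}^2\big\|\ay^{i-1+\ep}\nabla^i\phi\big\|_{L^2(\cM_\sigma)}\leq C(\ep)\big\|\ay^{1+\ep}L_\sigma\phi\big\|_{L^2(\cM_\sigma)}.
\end{equation}
\end{lem}

\begin{proof}
In 1 the operator is onto, because $2-n-\beta<\beta_*$. If $G$ is a right inverse at $\sigma_0$, then $G(L_\sigma G)^{-1}$ is one for $\sigma$ near $\sigma_0$. We combine these by a partition of unity in $\sigma$.

The left side of \eqref{elliptic estimate} is the Sobolev norm of weight $\beta_*-\ep$. At this weight $L_\sigma$ is injective and Fredholm, hence bounded below. The bound is locally uniform in $\sigma$, and $[0,1]$ is compact.
\end{proof}

The rest of this section provides examples.

\begin{lem}\label{positive}
If $\cM$ has a Jacobi field $J_0\geq c\ay^{\beta_*}$ with $c>0$, then $\cM$ is nondegenerate.
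\end{lem}

\begin{proof}
Let $J=O(r^\beta)$ be a Jacobi field with $\beta<\beta_*$. Then $h=J/J_0$ tends to zero at infinity and solves $\operatorname{div}(J_0^2\nabla h)=0$. By the maximum principle, $h=0$.
\end{proof}

By \cite[Lemma 2.1]{GS}, this applies to the model of Vel\'azquez's solution, with $J_0$ the normal component of the position vector.

\begin{lem}\label{low}
Let $3\leq n\leq6$ and $p+q=n-1$ with $p,q\geq1$. There is a nondegenerate minimal hypersurface tangent at infinity to the minimal cone over $\mathbb S^p\times\mathbb S^q$. This cone is unstable.
\end{lem}

\begin{proof}
By \cite{A} and \cite[Sections 3 and 4]{M}, there is a minimal hypersurface
\[
\cM=\{(\mathsf a(s)\xi,\mathsf b(s)\xi')\,|\,s\geq0,\ \xi\in\mathbb S^p,\ \xi'\in\mathbb S^q\}
\]
tangent to the cone at infinity, with $\mathsf a(0)>0$ and $\mathsf b(0)=0$. Writing $(\mathsf a',\mathsf b')=(\cos\varphi,\sin\varphi)$, we have
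\[
\varphi'=\frac{q\cos\varphi}{\mathsf b}-\frac{p\sin\varphi}{\mathsf a},\qquad\varphi(0)=\frac\pi2,\qquad\varphi'(0)=-\frac{p}{(q+1)\mathsf a(0)}.
\]
For $s>0$, the right side of the equation is negative at $\varphi=\pi/2$ and positive at $\varphi=0$. Hence $\mathsf a',\mathsf b'>0$ for $s>0$. The unit normal is $\nu=(\mathsf b'\xi,-\mathsf a'\xi')$.

Let $e$ be a unit vector in $\R^{p+1}$ or in $\R^{q+1}$. At $y\in\cM$, the Jacobi field $\nu\cdot e$ equals $y\cdot e$ times $\mathsf b'/\mathsf a$ or $-\mathsf a'/\mathsf b$. This factor is smooth, nowhere zero, and comparable to $1/r$ in size at infinity.

Now let $J=O(r^\beta)$ be a Jacobi field with $\beta<\beta_*$, so that also $\nabla J=O(r^{\beta-1})$. Let $J_e$ be its odd part under the reflection in $e^\perp$. Then $h=J_e/(\nu\cdot e)$ is smooth, tends to zero at infinity, and solves $\operatorname{div}((\nu\cdot e)^2\nabla h)=0$. Testing with $(\pm h-c)_+$ for $c>0$ gives $h=0$. Thus $J$ is even under all these reflections, so it is $O(p+1)\times O(q+1)$ invariant.

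In the variable $\ln r$, the function $J$ solves an ordinary differential equation whose coefficients converge exponentially to those of
\[
J''+(n-2)J'+(n-1)J=0.
\]
For $3\leq n\leq6$ the characteristic roots are not real, which means that the cone is unstable. Both have real part $\beta_*$. Hence every nonzero solution has $|J|+|J'|\geq cr^{\beta_*}$, and we conclude that $J=0$.
\end{proof}

\begin{lem}\label{fourteen}
In $\R^{14}$ there is a smooth family of nondegenerate minimal hypersurfaces, tangent to a regular cone at infinity, such that $\cM_1$ is not similar to $\cM_0$.
\end{lem}

\begin{proof}
Let $Sp(3)$ act on the space $\R^{14}$ of traceless quaternionic Hermitian $3\times3$ matrices. The orbit space is a plane sector of angle $\pi/3$. If $\theta/3$ is the polar angle measured from the bisector, the orbits have volume $c\,r^{12}\cos^4\theta$. The bisector gives the cone $\cC$ over Cartan's minimal isoparametric hypersurface $\Gamma$, for which $|A_\Gamma|^2=24$.

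There is a smooth invariant minimal hypersurface $\cM_0$ whose profile curve leaves the side $\theta=\pi/2$ orthogonally \cite{FK}. Let $\varphi$ be the angle between this curve and the radial direction. With a prime denoting $r$ times the arclength derivative,
\[
(\ln r)'=\cos\varphi,\qquad\theta'=-3\sin\varphi,\qquad\varphi'=-13\sin\varphi+12\tan\theta\cos\varphi.
\]
By L'H\^opital's rule, $z=\tan\varphi/\tan\theta$ has initial value $15/13$. It satisfies
\[
\cos\varphi\,(\ln z)'=-13+\frac{12}z+3z\,\frac{\cos^2\varphi}{\cos^2\theta}.
\]
The right side equals $2$ when $z=1$ and is at most $-1$ when $z=2$. So $1<z<2$ along the whole curve. Since $d\ln\sin\theta/d\ln r=-3z$, we get $cr^{-6}\leq\sin\theta\leq Cr^{-3}$. Thus $\cM_0$ is embedded and tangent to $\cC$ at infinity, with $\zeta_0=O(r^{-2})$. The normal component of its position vector is the Jacobi field $r\sin\varphi\geq cr^{-5}$. As $\beta_*=-11/2$, Lemma \ref{positive} shows that $\cM_0$ is nondegenerate.

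The coordinate function $\omega_1$ on $\Gamma$ has $\mu=12-24$ in \eqref{roots}. The larger root is $\gamma_1=\frac12(\sqrt{73}-11)\in(-2,-1)$. Let $w_0$ be a smooth function on $M$ equal to $r^{\gamma_1}\omega_1$ for $r\geq2$, and choose a noncritical $\beta\in(-2,\gamma_1)$. Consider the mean curvature of
\[
Y_0+(\sigma w_0+w)N_0 .
\]
Its linearization applied to $w_0$ is $O(r^{\gamma_1-5})$, and its nonlinear terms are $O(r^{2\gamma_1-3})$. So it is a smooth map from a neighborhood of zero in $\R\times C^{2,\alpha}_\beta$ to $C^{0,\alpha}_{\beta-2}$. Its derivative in $w$ at zero has a right inverse by Lemma \ref{elliptic}. The implicit function theorem and elliptic regularity give, for small $\sigma\geq0$, a smooth family with
\[
\zeta_\sigma=\sigma r^{\gamma_1}\omega_1+O(r^\beta).
\]
Its members are nondegenerate by openness.

Suppose that a similarity maps $\cM_0$ to $\cM_\sigma$. Its linear part preserves $\cC$. Its translation vector $e$ satisfies $e\cdot N_\cC\equiv0$, since $\zeta_0$ and $\zeta_\sigma$ tend to zero. A regular cone is not invariant under any translation, so $e=0$. Then $\zeta_\sigma=O(r^{-2})$, which forces $\sigma=0$. It remains to rescale the parameter interval to $[0,1]$.
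\end{proof}

\section{Admissible scales and the approximate flow}\label{admissible}

From now on we fix the data of Theorem \ref{main} and work in the coordinates of $U$. We consider times $|t|<t_1$, where $t_1>0$ will be decreased finitely many times. Set $\ell=0$ for $t\geq0$. By \eqref{adm}, every positive power of $\ell$ is Lipschitz. In particular,
\begin{equation}\label{flat}
\ell\leq C(k)|t|^k\qquad\text{for every }k.
\end{equation}
Fix a smooth nonincreasing function $\chi$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. A cut-off function such as $\chi(\,\cdot\,/\ell)$ is understood to vanish when $t\geq0$.

The link $\Gamma$ bounds a domain in $\mathbb S^n$. Truncate the solid cone over this domain and round off the edge. The boundary is a compact connected hypersurface $S\subset U\cap B(O;1)$ which is smooth away from $O$ and coincides with $\cC\cup\{O\}$ in a ball $B(O;3c_0)$. Let $N_S$ be its Euclidean unit normal, extending $N_\cC$.

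Let $\cS$ be the manifold obtained by gluing
\[
\{(y,t)\in M\times(-t_1,0)\,|\,\ay<4\}\quad\text{and}\quad\{(x,t)\in S\times(-t_1,t_1)\,|\,|x|>2\ell(t)\}
\]
along $x=\ell(t)y$. Its time slices are closed for $t<0$ and equal $S\setminus\{O\}$ for $t\geq0$. Write $r=|x|$, $\sigma=\sigma(t)$ and $\hat\zeta=\ell\,\zeta_\sigma(x/\ell)$, with $\hat\zeta=0$ for $t\geq0$. On the two pieces we set, respectively,
\begin{align*}
X&=\ell\,Y_\sigma(y),&N&=N_\sigma(y),&\rho&=\ell\ay,\\
X&=x+\chi(r/c_0)\,\hat\zeta N_S(x),&N&=N_S(x),&\rho&=r.
\end{align*}
These definitions agree on the overlap. Where $\rho<c_0$ and $t<0$, the map $X$ parametrizes part of $\ell\cM_\sigma$, and we may use $y=x/\ell$ as the coordinate. Let $D$ be the time derivative at fixed $y$ where $\rho\leq2\ell$, and at fixed $x$ where $\rho\geq3\ell$. In between, let it be a convex combination of the two whose coefficients depend only on $y$.

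There is $\epsilon_1>0$ with the following two properties. The map $X+vN$ embeds each time slice whenever $v$ is a $C^1$ function with $|v|\leq\epsilon_1\rho$, and
\begin{equation}\label{segments}
\text{the segments }\{x+sN_S(x)\,|\,|s|\leq2\epsilon_1|x|\},\ x\in S\setminus\{O\},\text{ are disjoint.}
\end{equation}
For such $v$ and a metric $g$, let
\[
\cE_g(v)=V-H,
\]
where $V$ is the normal velocity and $H$ is the mean curvature of $X+vN$ with respect to $g$. Both refer to the unit normal $\nu$ on the side of $N$, and the mean curvature vector is $H\nu$. The MCF equation is $\cE_g(v)=0$. We write $\cE=\cE_{\bar g}$.

We use two classes of smooth functions on $\cS$. In both, the bound is required for all $i,j\geq0$ and $\ep\in(0,\delta)$, with a constant depending on $i,j,\ep$:
\[
\cA^k:\ |\nabla^iD^jv|\leq C\rho^{k-i-\ep},\qquad\qquad\cA^k_0:\ |\nabla^iD^jv|\leq C\ell^{\delta-\ep}\rho^{k-\delta-i}.
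\]
Let $\cA^\infty=\bigcap_k\cA^k$. Since $\ell\leq\rho$, we have $\cA^k_0\subset\cA^k$ and $\cA^k\cdot\cA^{k'}_0\subset\cA_0^{k+k'}$. By \eqref{adm},
\begin{equation}\label{base}
\hat\zeta\in\cA^1_0,\qquad DX\in\cA_0^1,\qquad DN\in\cA_0^0.
\end{equation}
Let $L_0$ be the Euclidean Jacobi operator of $X$, and let $\vartheta_0$ be the Euclidean normal component of $N$. These constructions also make sense for $\ell\equiv0$, that is, over the static cone. In that case we write $\cE_\cC$ for $\cE$.

\begin{lem}\label{step}
Let $k\geq2$. The following statements hold near $\rho=0$.

1. If $v\in\cA^2$ and $w\in\cA^k$, then $\cE(v)\in\cA^0$ and
\[
\cE(v+w)-\cE(v)+L_0(\vartheta_0w)\in\cA^{k-1}.
\]
If $w\in\cA_0^k$, this expression lies in $\cA_0^{k-1}$.

2. Over the static cone, every $e\in\cA^{k-2}$ equals $L_\cC w$ for some $w\in\cA^k$. If $e$ is independent of $t$, so is $w$.

3. If $k$ is an integer, every $e\in\cA_0^{k-2}$ equals $L_0(\vartheta_0w)$ for some $w\in\cA_0^k$.
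\end{lem}

\begin{proof}
1. Write $[v]=(v/\rho,\nabla v,\rho\nabla^2v)$. Dilating by $1/\rho$ shows that $\rho H=G(\rho,[v])$, where $G$ is a smooth function. It also depends smoothly on the rescaled $2$-jets of $X$ and $N$, which are bounded and lie in $\cA^0$. The argument $\rho$ enters through the metric $\bar g(\rho\,\cdot)$, which is Euclidean at $\rho=0$. Thus $G(0,0)=0$, and the linearization of $\rho^{-1}G(0,\cdot)$ at zero is $w\mapsto L_0(\vartheta_0w)$.

Now $\rho$, $[v]$ and $[w]$ lie in $\cA^1$. By Taylor's formula, the change in $H$ differs from $L_0(\vartheta_0w)$ by $\rho^{-1}[w]$ times a factor in $\cA^1$. The velocity is $\bar g(D(X+vN),\nu)$. By \eqref{base} it lies in $\cA^1$, and its change lies in the same class as $w$. This proves 1.

2. Cut $e$ off away from the vertex and apply the inverse in (F1) for a weight slightly below $k$. The result does not change as the weight increases to $k$, and the inverse commutes with $\partial_t$. Elliptic regularity bounds the higher derivatives.

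3. Cut $e$ off inside $\{\rho<c_0\}$ and regard it as a function on $M\times(-t_1,0)$. By \eqref{adm}, the condition $e\in\cA_0^{k-2}$ is equivalent to
\[
|\nabla_y^i\partial_t^je|\leq C\ell^{k-2-\ep}\ay^{k-2-\delta-i},
\]
with $\partial_t$ taken at fixed $y$. Let $G_\sigma$ be the right inverse of Lemma \ref{elliptic} for the weight $k-\delta$. Then $w=\vartheta_0^{-1}\ell^2G_\sigma e$ satisfies the same bounds with $k$ in place of $k-2$. At fixed $x\neq O$, all its derivatives tend to zero as $t\nearrow0$. Hence its extension by zero is smooth on $\cS$.
\end{proof}

Fix a nonzero Jacobi field $r^\gamma\psi(\omega)$ of $\cC$ with $\gamma\geq2$.

\begin{prop}\label{approximate}
After decreasing $t_1$, there is $v\in\cA^2$ with $|v|\leq\epsilon_1\rho/2$ and the following properties.

1. The error $f=\cE(v)$ satisfies $|\nabla^iD^jf|\leq C(i,j,k)|t|^k\rho^k$ for all $i,j,k$.

2. For $6\ell<r<c_0$, we have $X+vN=x+\hat hN_\cC$ with
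\begin{equation}\label{speed}
|\partial_t\hat h-r^\gamma\psi|\leq C(r^{\gamma+3/4}+\ell^{\delta/2}).
\end{equation}
\end{prop}

\begin{proof}
We use asymptotic summation. If $w_i\in\cA^{k+i}$ for $i\geq0$, then $\chi(\rho/s)w_i\to0$ in each seminorm of $\cA^{k+i-1}$ as $s\to0$. Countably many seminorms suffice. So if $s_i\to0$ fast enough, the sum $\sum_i\chi(\rho/s_i)w_i$ differs from $w_0+\dots+w_{j-1}$ by an element of $\cA^{k+j}$, for every $j$. The same holds for the classes $\cA_0^k$.

\emph{Step 1: the cone.} This step is a formal version of the construction in \cite{CHS}. By Lemma \ref{step}, an error in $\cA^{k-2}$ can be improved to one in $\cA^{k-1}$ by a correction in $\cA^k$. Starting from $0$ and summing the corrections, we get a time independent $b_*\in\cA^2$ with $\cE_\cC(b_*)\in\cA^\infty$. Since $L_\cC(r^\gamma\psi)=0$, we have $\cE_\cC(b_*+t\,r^\gamma\psi)\in\cA^{\gamma-1}$. Repeating the iteration gives
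\[
b=b_*+t\,r^\gamma\psi+b_1,\qquad b_1\in\cA^{\gamma+1},\qquad\cE_\cC(b)\in\cA^\infty.
\]

\emph{Step 2: the tip.} Let $v_0=(1-\chi(\rho/3\ell))b$, which lies in $\cA^2$. We claim that
\begin{equation}\label{transplant}
\cE(v_0)-(1-\chi(\rho/3\ell))\,\cE_\cC(b)\in\cA_0^0.
\end{equation}
Where $\rho\leq6\ell$, this holds because $\cA^0$ and $\cA^0_0$ coincide there. Where $\rho\geq6\ell$, the expression equals $\cE_\cC(b+\hat\zeta)-\cE_\cC(b)$. Its velocity part lies in $\cA_0^1$.

For the mean curvature part, use the function $G$ of the previous proof over the static cone. Since $\cC$ and $\cM_\sigma$ are minimal, $G(0,0)=G(0,[\hat\zeta])=0$. Hence $G(r,[b]+[\hat\zeta])-G(r,[b])$ is a mixed second difference of $G$, with increments $(r,[b])\in\cA^1$ and $[\hat\zeta]\in\cA_0^0$. It therefore lies in $\cA_0^1$, and dividing by $r$ proves \eqref{transplant}.

Now iterate parts 1 and 3 of Lemma \ref{step} and sum the corrections. We get $v_1\in\cA_0^2$ with $\cE(v_0+v_1)\in\cA^\infty$. Multiply $v_0+v_1$ by $\chi(\rho/s)$, with $s$ so small that the product is at most $\epsilon_1\rho/4$ in absolute value. Its error on all of $\cS$ still lies in $\cA^\infty$.

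\emph{Step 3: the singular time.} Suppose that the Taylor series of the error at $t=0$, at fixed $x\in S\setminus\{O\}$, starts with $t^jf_j(x)$. Then $f_j$ vanishes to infinite order at $O$. Adding $t^{j+1}w_j(x)$ to the graph function leaves the lower terms equal to zero. It changes $f_j$ by $(j+1)\bar g(N,\nu)w_j$, where $\nu$ is the normal at $t=0$. So we can remove all terms in turn, and every $w_j$ vanishes to infinite order at $O$.

If $s_j\to0$ fast enough, the series
\[
(1-\chi(\rho/3\ell))\sum_{j\geq0}\chi(|t|/s_j)\,t^{j+1}w_j(x)
\]
converges in $\cA^\infty$. Add it to the function of Step 2, call the result $v$, and decrease $t_1$ so that $|v|\leq\epsilon_1\rho/2$. Then $f=\cE(v)$ lies in $\cA^\infty$ and vanishes to infinite order at $t=0$.

Where $\rho>3\ell$, Taylor's formula at fixed $x$ gives 1. Where $\rho\leq3\ell$, it follows from \eqref{flat}. Finally, for $6\ell<r<c_0$, the difference $\hat h-b$ is a sum of elements of $\cA_0^1$ and $\cA^\infty$. This gives \eqref{speed}.
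\end{proof}

\section{Construction of the flow and the metric}\label{construction}

Let $\hat X=X+vN$ be the approximate flow. Let $\hat\nu,\hat V,\hat H,\hat A$ be its normal, velocity, mean curvature and second fundamental form with respect to $\bar g$. From now on, $\nabla$, $\Delta$ and $d\mu$ refer to its induced metric $\hat g_t$. Let $\partial_t^\perp$ be the time derivative along its normal trajectories, and set
\[
q=|\hat A|^2+\operatorname{Ric}_{\bar g}(\hat\nu,\hat\nu),\qquad L=\Delta+q,\qquad P=\partial_t^\perp-L.
\]
We have $|\nabla\rho|+\rho|\hat A|\leq C$. Since $D\hat X\in\cA^1$, $q\in\cA^{-2}$ and $\hat H=\hat V-f$, we also have, for every $\ep>0$,
\begin{equation}\label{geometry}
|\hat V|+|\hat H|+|\partial_t^\perp\rho|\leq C\rho^{1-\ep},\qquad|\partial_t^\perp\hat g_t|+\rho^2|\partial_t^\perp q|\leq C\rho^{-\ep}.
\end{equation}

Let $\vartheta=\bar g(N,\hat\nu)$. We look for the flow in the form
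\[
X_u=\hat X+\vartheta^{-1}uN,
\]
and write $E_g(u)=\cE_g(v+u/\vartheta)$. The displacement $\vartheta^{-1}uN$ has normal component $u$. By the first variation formulas,
\begin{equation}\label{expansion}
E_{\bar g}(u)=f+f_1u+Pu+Q(u).
\end{equation}
Here $f_1=\vartheta^{-1}\nabla_{N^\top}f$ comes from the tangential component, and $Q$ vanishes to second order in $(u,\nabla u,\nabla^2u,Du)$.

Next we define the regions used in the construction. Let
\[
R(t)=\ell(t)^a,\qquad a=\frac{\delta}{10(\gamma+1)}.
\]
Then $\ell\ll R^5\ll R$ as $t\nearrow0$, and $\ell^{\delta/2}=(R^5)^{\gamma+1}$. By \eqref{speed}, we can fix $c_1\in(0,c_0/3)$ so that
\begin{equation}\label{monotone}
|\partial_t\hat h|\geq\tfrac13r^{\gamma+1/2}\quad\text{on}\quad\cV=\big\{R^5<r<3c_1,\ |\psi|>\tfrac12r^{1/2}\big\}.
\end{equation}
The damping potential is $W=\Win+\Wout$, where
\[
\Win=\rho^{-3}\chi\Big(\frac{\rho}{16R^5}\Big),\qquad\Wout=r^{-3}\,\eta\;\chi\Big(\frac r{c_1}\Big)\Big(1-\chi\Big(\frac r{8R^5}\Big)\Big),
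\]
and $\eta=1-\chi(r^{-1/2}|\psi|)$. Note that $\operatorname{supp}\Wout\subset\cV$.

For $z\in\cS$ with $|t|\leq t_1/2$, let $\mathcal Q_z$ be the parabolic cylinder centered at $z$ of radius $c\rho(z)^2$, whose time lines follow $D$. Here $c$ is a small constant, chosen after $t_1$. Let $|u|_k(z)$ be the parabolic $C^{k,\alpha}$ norm of $u$ on $\mathcal Q_z$. The letter $m$ denotes an exponent which may increase from line to line.

The first key estimate provides two right inverses. We prove it in Section \ref{L2}.

\begin{prop}\label{linear}
After decreasing $t_1$, there is a smooth nondecreasing function $\Theta:(0,1]\to(0,1]$ such that, for all $i,j,k$,
\begin{gather}
\Theta(s)\leq C(k)s^k,\qquad\Theta(s^4)\leq\Theta(s)^4,\qquad s\Theta'(s)\leq(1+|\ln s|)\Theta(s),\label{Theta}\\
|\nabla^iD^jf|+|\nabla^iD^jf_1|\leq C(i,j,k)|t|^k\Theta(\rho).\label{f Theta}
\end{gather}
Moreover, there are linear operators $G_1$ and $G_2$ with the following properties, for functions $e$ supported in $\{|t|\leq t_1/2\}$.

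1. If $|e|_0\leq\Theta(\rho)$, then $(P+W)G_1e=e$ and $|G_1e|_2\leq C\rho^{-m}\Theta(\rho)$.

2. Suppose that $e$ is supported in $\{\rho\leq2R\}$ and that $|e|_0\leq\Theta(R)^{3/2}$ where $\rho\leq3R$. Then $PG_2e=e$ in $\{\rho<4R\}$, and $|G_2e|_2\leq C\ell^{-m}\Theta(R)^{3/2}$ where $\rho\leq3R$.
\end{prop}

Consider the smooth symmetric tensors $g$ which equal $\bar g$ outside $B(O;3c_1)$ and satisfy
\begin{equation}\label{K}
|\partial^j(g-\bar g)(x)|\leq c_2\,\Theta(|x|)^{1/2}\qquad(0\leq j\leq4).
\end{equation}
Here $c_2>0$ is so small that these tensors are uniformly positive definite. Let $\cK$ be the closure of this set in $C^3$. It is convex, and it is compact by the Arzel\`a--Ascoli theorem.

The second key estimate solves the MCF in a given metric $g$ near the tip and in $\bar g$ elsewhere, up to a force supported in $\cV$. We prove it in Section \ref{smooth}.

\begin{prop}\label{nonlinear}
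If $\tau>0$ is small enough, then for every $g\in\cK$ there are functions $u$ and $F$ on $\cS\cap\{|t|<\tau\}$, with $\operatorname{supp}F\subset\operatorname{supp}\Wout$, such that
\begin{equation}\label{forced}
E_{\bar g}(u)+\chi\Big(\frac\rho{2R^5}\Big)\big(E_g(u)-E_{\bar g}(u)\big)=F.
\end{equation}
They depend continuously on $g$, locally in the parabolic $C^{2,\alpha}$ norm, and
\begin{equation}\label{u small}
|u|_2\leq C(k)\tau^k\rho^k\qquad\text{for every }k.
\end{equation}
On $\{\rho\geq6R^5,\ |t|\leq\tau/2\}$ they are smooth, and for all $i,j,k$
\begin{equation}\label{smooth bounds}
|\nabla^iD^ju|+\Theta(\rho)^{-1/2}|\nabla^iD^jF|\leq C(i,j,k)\tau^k\rho^k.
\end{equation}
The constants do not depend on $\tau$ or $g$.
\end{prop}

The next observation turns a force into a change of metric.

\begin{lem}\label{lapse}
Suppose that a smooth family of hypersurfaces foliates an open set, with normal $\nu$, velocity $V\neq0$ and mean curvature $H$ with respect to $\bar g$. If $F=V-H$ satisfies $F/V<1$, then the family is a MCF for the metric
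\[
g=\bar g-\frac FV\,\nu^\flat\otimes\nu^\flat,\qquad\text{where }\nu^\flat=\bar g(\nu,\cdot).
\]
\end{lem}

\begin{proof}
In coordinates which follow the normal trajectories, $\bar g=V^2dt^2+g_t$ and $g=\lambda^2V^2dt^2+g_t$, where $\lambda=(1-F/V)^{1/2}$. The second fundamental form is $-\frac12\partial_tg_t$ divided by the velocity. So for $g$ the velocity is $\lambda V$ and the mean curvature is $H/\lambda$. These agree, because $\lambda^2V=H$.
\end{proof}

\begin{thm}\label{existence}
If $\tau$ is small enough, there is a smooth metric $g\in\cK$ for which the function $u$ of Proposition \ref{nonlinear} satisfies $E_g(u)=0$ for $|t|<\tau/8$. The map $X_u$ parametrizes a smooth MCF $\{\Sigma_t\}_{-\tau/10\leq t<0}$ of closed, connected, embedded hypersurfaces in $(U,g)$. Moreover, for all $j,k$,
\begin{equation}\label{metric small}
|\partial^j(g-\bar g)(x)|\leq C(j,k)\,\tau^k\,\Theta(|x|)^{1/2}.
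\end{equation}
\end{thm}

\begin{proof}
Let $g\in\cK$, and let $u$ and $F$ be given by Proposition \ref{nonlinear}. Throughout the proof, $|t|<\tau$.

\emph{Step 1: points of $\cV$ are not visited again outside the tip.} Where $\rho>R^5$, we have $X_u=x+hN_S$ with $|h|\leq2\epsilon_1|x|$. By \eqref{monotone} and \eqref{u small},
\begin{equation}\label{monotone u}
|\partial_th|\geq\tfrac14r^{\gamma+1/2}\qquad\text{on }\cV.
\end{equation}
We claim that
\begin{equation}\label{injective}
z\in\{\rho>R^5\},\quad z'\in\cV,\quad X_u(z)=X_u(z')\quad\Longrightarrow\quad z=z'.
\end{equation}
Indeed, by \eqref{segments} the two points have the same $x$, so $z\in\cV$ as well. Since $R$ is nonincreasing, the times $t$ with $(x,t)\in\cV$ form an interval. On this interval $h(x,\cdot)$ is strictly monotone by \eqref{monotone u}.

\emph{Step 2: a new metric.} Let $\cF=\operatorname{supp}\Wout\cap\{|t|\leq\tau/4\}$, a subset of $\cV$. Its intersection with $\{r\geq s\}$ is compact for every $s>0$, so $X_u(\cF)\cup\{O\}$ is compact. Let $\nu$ and $V$ be the normal and the velocity of $X_u$ with respect to $\bar g$. Define
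\[
\Psi(g)=\bar g-\chi\Big(\frac{8|t|}\tau\Big)\frac FV\,\nu^\flat\otimes\nu^\flat\quad\text{on }X_u(\cF),\qquad\Psi(g)=\bar g\quad\text{elsewhere}.
\]
This is well defined by \eqref{injective}.

By \eqref{smooth bounds} and \eqref{monotone u}, the map $X_u$ is a diffeomorphism from a neighborhood of $\cF$ onto an open subset of $U$. Hence $\Psi(g)$ is smooth away from $O$. Every derivative of $X_u^{-1}$, $1/V$ and $\nu$ is bounded there by a power of $1/r$, and $|X_u|\geq r$. So \eqref{smooth bounds} shows that $\Psi(g)$ satisfies \eqref{metric small}. In particular $\Psi(g)$ is smooth at $O$, and $\Psi(g)\in\cK$ when $\tau$ is small.

\emph{Step 3: a fixed point.} Suppose that $g_i\to g$ in $\cK$. The corresponding $X_u$, $\nu$, $V$ and $F$ converge locally uniformly on $\cF$. Thus any subsequential limit of $\Psi(g_i)$ in the compact set $\cK$ agrees with $\Psi(g)$ on $X_u(\cF)$ and with $\bar g$ elsewhere. So $\Psi:\cK\to\cK$ is continuous. By Schauder's fixed point theorem there is $g\in\cK$ with $g=\Psi(g)$. This metric is smooth and satisfies \eqref{metric small}.

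\emph{Step 4: the equation.} Take this $g$, and let $z\in\cS$ have $|t|<\tau/8$. There are three cases.
\begin{itemize}
\item If $\rho\leq2R^5$, then $F=0$ and \eqref{forced} reads $E_g(u)=0$.
\item If $\rho>2R^5$ and $z\notin\cF$, then $F=0$. By \eqref{injective}, $X_u(z)\notin X_u(\cF)\cup\{O\}$, so $g=\bar g$ near $X_u(z)$. Hence $E_g(u)=E_{\bar g}(u)$, and this vanishes by \eqref{forced}.
\item If $z\in\cF$, then \eqref{forced} reads $E_{\bar g}(u)=F$ near $z$. Lemma \ref{lapse} gives $E_g(u)=0$.
\end{itemize}
Thus $u$ is a $C^{2,\alpha}$ solution of a quasilinear parabolic equation with smooth coefficients, so it is smooth. The time slices are embedded, because $|v+u/\vartheta|\leq\epsilon_1\rho$. For $t<0$ they are closed and connected.
\end{proof}

\section{Type II singularity and boundedness of the mean curvature}\label{singularity}

\begin{prop}\label{behavior}
The flow of Theorem \ref{existence} satisfies statements 2--4 of Theorem \ref{main}.
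\end{prop}

\begin{proof}
The flow is parametrized by $X+\tilde vN$ with $\tilde v=v+u/\vartheta$. Since $v\in\cA^2$, estimate \eqref{u small} gives
\begin{equation}\label{total}
|\tilde v|+\rho|\nabla\tilde v|+\rho^2|\nabla^2\tilde v|+|D\tilde v|\leq C\rho^{3/2}.
\end{equation}
Also $\rho$ is comparable to $|X_u|+\ell$. The dilations of $g$ about $O$ converge smoothly to the Euclidean metric.

The function $u$ is smooth across $t=0$ at every $x\neq O$, so $\Sigma_t$ converges smoothly away from $O$. By \eqref{flat}, $\ell/\sqrt{-t}\to0$. So on each fixed annulus, $(-t)^{-1/2}\Sigma_t$ is the graph over $\cC$ of a function which tends to zero in $C^2$. Its area in $B(O;s)$ is at most $C(s+\ell/\sqrt{-t})^n$. This proves 2.

Let $\ell_i=\ell(t_i)$ and $t=t_i+\ell_i^2s$ with $s$ bounded. Since $\ell$ is Lipschitz, $\ell(t)/\ell_i\to1$. Then \eqref{adm} gives $\sigma(t)\to\sigma_\infty$. By \eqref{total}, the hypersurfaces $\ell_i^{-1}\Sigma_t$ converge locally in $C^2$ to $\cM_{\sigma_\infty}$. Interior estimates for the MCF make the convergence smooth. Moreover $|A_{\Sigma_t}|\leq C/\rho$, and $\cM_\sigma$ is not flat. So the maximum of $|A_{\Sigma_t}|$ is attained where $\rho\leq C\ell$. This proves 3.

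Finally, the mean curvature of a MCF is its normal velocity. By \eqref{base} and \eqref{total},
\[
|H_{\Sigma_t}|\leq C|D(X+\tilde vN)|\leq C\rho^{1/2},
\]
which proves 4.
\end{proof}

\section{$L^2$ estimates in Proposition \ref{linear}}\label{L2}

We first show that the damping is strong near the vertex, although it vanishes near the nodal set of $\psi$.

\begin{lem}\label{Poincare}
There is a function $\Lambda(s)\geq0$, tending to infinity as $s\searrow0$, such that
\[
\int\big(|\nabla\phi|^2+W\phi^2\big)\,d\mu\geq c\int_{\{\rho\leq c_1\}}\Lambda(\rho)\rho^{-2}\phi^2\,d\mu
\]
for every smooth compactly supported function $\phi$ on a time slice.
\end{lem}

\begin{proof}
Let $\Lambda(r)$ be the lowest eigenvalue of $-\Delta_\Gamma+r^{-1}\eta(r,\cdot)$ on $\Gamma$. Testing with a constant gives $\Lambda(r)\leq1/r$. Suppose that $\Lambda(r_i)$ stays bounded for some $r_i\to0$. The normalized eigenfunctions are then bounded in $H^1(\Gamma)$. A subsequence converges in $L^2$ to a function of norm one which vanishes almost everywhere on $\{\psi\neq0\}$. This is impossible, since the nodal set of $\psi$ has measure zero. Hence $\Lambda\to\infty$.

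On $\{16R^5\leq r\leq c_1\}$ we have $W\geq r^{-3}\eta$, and $\hat g_t$ is uniformly equivalent to the cone metric. There we apply the eigenvalue inequality on each level set of $r$. On $\{\rho\leq16R^5\}$ we have $W\geq\rho^{-3}\geq\Lambda(\rho)\rho^{-2}$.
\end{proof}

Now we choose $\Theta$. Enumerate as $f^{(1)},f^{(2)},\dots$ the countably many functions
\[
s\mapsto\sup_{\rho\leq s,\ t\neq0}|t|^{-k}\big(|\nabla^iD^jf|+|\nabla^iD^jf_1|\big).
\]
Each vanishes to infinite order at $s=0$, by Proposition \ref{approximate}. Choose a decreasing sequence $s_k\leq e^{-k}$ such that, for $s\leq s_k$,
\[
\Lambda(s)\geq k^3,\qquad f^{(i)}(s)\leq s^k\quad(i\leq k).
\]
Let $K\geq0$ be a smooth nonincreasing function on $(0,1]$ which tends to infinity at $0$ and satisfies $K\leq k$ on $[s_{k+1},1]$ for every $k\geq1$. Set
\[
\Theta(s)=\exp\Big(-\int_s^1K(s')\,\frac{ds'}{s'}\Big).
\]
Then $K\leq1+|\ln s|$, and $-\ln\Theta$ is a convex function of $|\ln s|$ which vanishes at $0$. This gives \eqref{Theta}. The inequality $\Theta(s)\geq s^{K(s)}$ gives \eqref{f Theta}. In addition,
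\begin{equation}\label{slow}
(1+K^2)/\Lambda\to0\qquad\text{as }s\searrow0.
\end{equation}

Below, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\cS,d\mu\,dt)$. Since $\partial_t^\perp d\mu=-\hat V\hat H\,d\mu$, the formal adjoint of $P$ is
\[
P^*=-\partial_t^\perp-L+\hat V\hat H.
\]

\begin{lem}\label{outer}
For all $\xi\in C_c^\infty(\cS)$, we have $\|\Theta(\rho)\xi\|\leq C\|\Theta(\rho)(P^*+W)\xi\|$.
\end{lem}

\begin{proof}
Let $w=\Theta(\rho)e^{Bt}$ and $\phi=w\xi$, where $B$ is a constant. Integration by parts gives
\[
\langle w(P^*+W)\xi,\phi\rangle=\iint|\nabla\phi|^2+\Big(W-q-|\nabla\ln w|^2+\partial_t^\perp\ln w+\tfrac12\hat V\hat H\Big)\phi^2.
\]
By \eqref{geometry}, the coefficient of $\phi^2$ is at least $W+B-C(1+K(\rho)^2)\rho^{-2}$. For small $\rho$, the negative term is absorbed by Lemma \ref{Poincare} and \eqref{slow}. Elsewhere it is bounded. So the right side is at least $\|\phi\|^2$ if $B$ is large, and the Cauchy--Schwarz inequality finishes the proof.
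\end{proof}

The next estimate holds without damping. It uses only the nondegeneracy of the models, and not their stability.

\begin{lem}\label{tip}
If $t_1$ is small enough, then for all $\xi\in C_c^\infty(\{\rho<4R\})$
\[
\|\Theta(R)^{3/2}\xi\|\leq C\|\Theta(R)^{3/2}P^*\xi\|.
\]
\end{lem}

\begin{proof}
By scaling, \eqref{elliptic estimate} holds on $\ell\cM_\sigma$ with $\rho$ in place of $\ay$. Since $v\in\cA^2$,
\[
|(L-L_0)\phi|\leq C\rho^{1/2}\sum_{i=0}^2\rho^{i-2}|\nabla^i\phi|.
\]
So for small $R$ and $\phi$ supported in $\{\rho<4R\}$, we may replace $L_0$ by $L$ in that estimate. Take $\ep\leq a/2$ and use $\ell\leq\rho\leq4R$. On each time slice we get
\begin{equation}\label{tip elliptic}
\int\big(|\nabla\phi|^2+\rho^{-2}\phi^2\big)\leq C\ell^{-2\ep}R^{2}\int|L\phi|^2\leq CR\int|L\phi|^2.
\end{equation}

Let $\phi\in C_c^\infty(\{\rho<4R\})$. Integrating by parts, first in space and then in time,
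\[
2\langle\partial_t^\perp\phi,L\phi\rangle=\iint\Big(\partial_i\phi\,\partial_j\phi\;\partial_t^\perp(\hat g_t^{ij}d\mu)-\phi^2\,\partial_t^\perp(q\,d\mu)\Big)dt.
\]
Apply \eqref{geometry} with $\ep=a/2$, so that $\rho^{-\ep}\leq R^{-1/2}$. By \eqref{tip elliptic}, the right side is at most $C\iint R^{1/2}|L\phi|^2\leq\frac12\|L\phi\|^2$ in absolute value. Expanding the square and using \eqref{tip elliptic} again,
\[
\|(\partial_t^\perp+L)\phi\|^2\geq\tfrac12\|L\phi\|^2\geq c\|R^{-3/2}\phi\|^2.
\]

Now take $\phi=\Theta(R)^{3/2}\xi$. Then
\[
(\partial_t^\perp+L)\phi=-\Theta(R)^{3/2}P^*\xi+\big(\hat V\hat H+\tfrac32\partial_t\ln\Theta(R)\big)\phi.
\]
Since $R$ is Lipschitz, \eqref{Theta} bounds the last coefficient by $C(1+|\ln R|)/R=o(R^{-3/2})$. So the last term can be absorbed when $t_1$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Let $e/\Theta(\rho)\in L^2$. By Lemma \ref{outer}, the linear functional
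\[
\Theta(\rho)(P^*+W)\xi\mapsto\langle e,\xi\rangle,\qquad\xi\in C_c^\infty(\cS),
\]
is well defined and has norm at most $C\|e/\Theta(\rho)\|$. It is represented by a unique element $w$ of the closure of its domain in $L^2$. Set $G_1e=\Theta(\rho)w$. Then $G_1$ is linear, $(P+W)G_1e=e$ in the sense of distributions, and
\[
\|G_1e/\Theta(\rho)\|\leq C\|e/\Theta(\rho)\|.
\]
In the same way, Lemma \ref{tip} gives a right inverse $G_2$ of $P$ on $\{\rho<4R\}$, with $\Theta(R)^{3/2}$ in place of $\Theta(\rho)$. Since $\cS$ has finite volume, the pointwise hypotheses on $e$ bound these $L^2$ norms.

It remains to pass to H\"older norms. Let $2\mathcal Q_z$ be the cylinder of twice the radius. By \eqref{Theta}, the functions $\rho$ and $\Theta(\rho)$ vary on it by factors close to one. The Lipschitz functions $R$ and $R^5$ vary on it by at most $Cc^2\rho^4$. So if $\rho\leq3R$ at $z$, then $2\mathcal Q_z\subset\{\rho<4R\}$, and $\ell$ and $\Theta(R)$ vary on it by bounded factors. If $\rho>3R$ at $z$, then $2\mathcal Q_z$ does not meet $\{\rho\leq2R\}$.

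After rescaling $2\mathcal Q_z$ to unit size, the operators $P$ and $P+W$ are uniformly parabolic, and all derivatives of their coefficients are uniformly bounded. For a solution $u$ of either equation, the interior estimate therefore reads
\[
|u|_2(z)\leq C\rho^{-m}\big(\|u\|_{L^2(2\mathcal Q_z)}+\|e\|_{C^{0,\alpha}(2\mathcal Q_z)}\big).
\]
This gives both bounds.
\end{proof}

\section{H\"older and smooth estimates in Proposition \ref{nonlinear}}\label{smooth}

In this section, $O(\tau^\infty)$ denotes a quantity bounded by $C(k)\tau^k$ for every $k$, uniformly in $g\in\cK$. Set
\[
\chi_R=\chi(\rho/R),\qquad\chi_\tau=\chi(|t|/\tau),\qquad\chi_*=\chi(8|t|/t_1),
\]
\[
Z_g(u)=\chi\Big(\frac\rho{2R^5}\Big)\big(E_g(u)-E_{\bar g}(u)\big).
\]
Let $\mathcal B$ be the Banach space of pairs $e=(e_1,e_2)$ supported in $\{|t|\leq t_1/2\}$, with $e_2$ supported in $\{\rho\leq2R\}$, and with finite norm
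\[
\|e\|_{\mathcal B}=\sup\frac{|e_1|_0}{\Theta(\rho)}+\sup_{\rho\leq3R}\frac{|e_2|_0}{\Theta(R)^{3/2}}.
\]
Given $e\in\mathcal B$, let
\[
u_1=G_1e_1,\qquad u_2=G_2e_2,\qquad u=u_1+\chi_Ru_2,
\]
and define $T(e)=(T_1,T_2)$ by
\begin{align*}
T_1&=-\chi_\tau\big(f+f_1u+[P,\chi_R]u_2\big)-\chi_*(1-\chi_R^2)\,Q(u),\\
T_2&=\chi_\tau\big(\Win u_1-Z_g(u)\big)-\chi_*\chi_R\,Q(u).
\end{align*}
We have $Pu=e_1-Wu_1+\chi_Re_2+[P,\chi_R]u_2$. Also $\chi_R=1$ on the supports of $\Win$ and $Z_g$. So if $T(e)=e$, then for $|t|<\tau$
\[
f+f_1u+Pu+Q(u)+Z_g(u)=-\Wout u_1.
\]
By \eqref{expansion}, this is \eqref{forced} with $F=-\Wout u_1$.

\begin{lem}\label{contraction}
If $\tau$ is small enough, then $T$ has a fixed point with $\|e\|_{\mathcal B}=O(\tau^\infty)$, which depends continuously on $g\in\cK$. The corresponding function $u$ satisfies \eqref{u small}.
\end{lem}

\begin{proof}
By \eqref{Theta}, the values of $\Theta$ on $[R/2,3R]$ differ by a factor of at most $CR^{-2}$. Also, every positive power of $\Theta(R)$ is $O(\ell^k)$ for all $k$. Thus Proposition \ref{linear} gives
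\begin{equation}\label{size}
|u|_2\leq C\|e\|_{\mathcal B}\cdot
\begin{cases}
\rho^{-m}\Theta(\rho)&\text{where }\rho\geq R/2,\\
\ell^{-m}\Theta(R)&\text{where }\rho\leq3R.
\end{cases}
\end{equation}
In particular, $|u|_2\leq C(k)\|e\|_{\mathcal B}\,\rho^k$ for every $k$. So $T$ is defined on a ball $\|e\|_{\mathcal B}\leq\epsilon_0$, with $\epsilon_0$ independent of $\tau$. We estimate its terms in turn.

(a) For $u$ and $u'$ coming from this ball, Taylor's formula gives
\[
|Q(u)-Q(u')|_0\leq C\rho^{-m}(|u|_2+|u'|_2)\,|u-u'|_2.
\]
We have $\rho^{-m}\Theta(\rho)^2\leq C\Theta(\rho)$ and $\ell^{-m}\Theta(R)^2\leq C\Theta(R)^{3/2}$. By \eqref{size}, the two terms containing $Q$ have Lipschitz constant at most $C\epsilon_0$ in $\mathcal B$. They vanish at $e=0$.

(b) By \eqref{f Theta}, the norm and the Lipschitz constant of $\chi_\tau(f+f_1u)$ are $O(\tau^\infty)$.

(c) The commutator is supported in $\{R\leq\rho\leq2R\}$, and
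\[
|[P,\chi_R]u_2|_0\leq C\ell^{-m}\Theta(R)^{1/2}\cdot\Theta(\rho)\,\|e\|_{\mathcal B}.
\]

(d) The terms $\Win u_1$ and $Z_g(u)$ are supported in $\{\rho\leq32R^5\}$. Near this set $\rho\leq R^4$ and $|X_u|\leq R^4$. The function $Z_g(u)$ is a combination of $g-\bar g$ and its first derivatives, evaluated at $X_u$. The coefficients are smooth functions of the jets of $u$ and $g$, with derivatives bounded by powers of $1/\ell$. Now use \eqref{K} for $j\leq3$. The norm $|\cdot|_0$ of either term, and its Lipschitz constant with respect to $e$, are at most
\[
C\ell^{-m}\Theta(R^4)^{1/2}\leq C\ell^{-m}\Theta(R)^{1/2}\cdot\Theta(R)^{3/2}.
\]

By \eqref{flat}, the factor $\ell^{-m}\Theta(R)^{1/2}$ in (c) and (d) is $O(\tau^\infty)$ on the support of $\chi_\tau$. Multiplication by $\chi_\tau$ costs only a power of $1/\tau$. Hence $\|T(0)\|_{\mathcal B}=O(\tau^\infty)$, and $T$ has Lipschitz constant at most $C\epsilon_0+O(\tau^\infty)$. Choose first $\epsilon_0$ and then $\tau$ small. Then $T$ is a contraction of the ball, and its fixed point has norm $O(\tau^\infty)$. Estimate \eqref{u small} follows from \eqref{size}.

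For $g,g'\in\cK$, the argument in (d) gives
\[
|Z_g(u)-Z_{g'}(u)|_0\leq C\ell^{-m}\min\big\{\|g-g'\|_{C^3},\Theta(R)^2\big\}\leq C\|g-g'\|_{C^3}^{1/8}\,\Theta(R)^{3/2}.
\]
So $T$ depends continuously on $g$. The contraction constant is uniform, so the fixed point does too.
\end{proof}

\begin{lem}
For the fixed point of Lemma \ref{contraction}, the functions $u$ and $F=-\Wout u_1$ are smooth on $\{\rho\geq6R^5,\ |t|\leq\tau/2\}$ and satisfy \eqref{smooth bounds}.
\end{lem}

\begin{proof}
Fix a point $z$ of this set, and consider the cylinder of radius $c\tau\rho(z)^2$ about it. On this cylinder $\chi_\tau=\chi_*=1$ and $Z_g=0$. In particular $g$, which is only of class $C^3$, does not appear in the equations. They read
\begin{align}
Pu+(f_1+\Wout)u+Q(u)&=\Wout\chi_Ru_2-f,\label{eq u}\\
Pu_2+\Win\chi_Ru_2&=\Win u-\chi_RQ(u),\label{eq u2}\\
(P+W)u_1&=-f-f_1u-[P,\chi_R]u_2-(1-\chi_R^2)Q(u).\label{eq u1}
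\end{align}
If $\rho>3R$ at $z$, then $\chi_R$ vanishes on the cylinder, and we omit $u_2$ and \eqref{eq u2}.

Let $\Theta_z$ be the value of $\Theta(\max\{\rho,R\})$ at $z$. Since $\rho\geq6R^5$, we have $\Theta_z\leq C(k)\rho^k$ for every $k$. Where $\rho\leq3R$, we have $\ell^{-1}\leq C\rho^{-1/a}$. So by Proposition \ref{linear} and Lemma \ref{contraction}, the $C^{2,\alpha}$ norms of $u$ and $u_2$ on the cylinder are $O(\tau^\infty)\rho^{-m}\Theta_z$.

Rescale the cylinder to unit size. This costs only powers of $\tau$ and $\rho$, so the rescaled norms are still small. The left side of \eqref{eq u} becomes a uniformly parabolic quasilinear operator with uniformly smooth coefficients, and it vanishes at $u=0$.

Suppose that $u$ and $u_2$ satisfy a bound of the above form in $C^{k,\alpha}$, with $k\geq2$. Differentiating \eqref{eq u} and applying the interior Schauder estimate gives such a bound for $u$ in $C^{k+1,\alpha}$, on a smaller cylinder. The right side of \eqref{eq u2} is then controlled in $C^{k-1,\alpha}$, so the same bound holds for $u_2$ in $C^{k+1,\alpha}$. By induction, every derivative of $u$ and $u_2$ near $z$ is $O(\tau^\infty)\rho^{-m}\Theta_z$, where $m$ depends on the order. This proves the estimate for $u$.

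For $u_1$ we use \eqref{eq u1}. Its last two terms vanish where $\rho<R$, and on a cylinder which meets $\{\rho\geq R\}$ we have $\Theta_z\leq C\Theta(\rho)$. The first two terms are controlled by \eqref{f Theta}. So every derivative of the right side is $O(\tau^\infty)\rho^{-m}\Theta(\rho)$. The function $u_1$ itself obeys this bound, by Proposition \ref{linear}. Interior estimates then give it for all derivatives of $u_1$, and hence of $F$. Finally, $\rho^{-m}\Theta(\rho)\leq C(m,k)\rho^k\Theta(\rho)^{1/2}$, which gives \eqref{smooth bounds}.
\end{proof}

These two lemmas prove Proposition \ref{nonlinear}, and the proof of Theorem \ref{main} is complete.

\end{document}
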